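\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathbb W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\Sst}{\mathfrak S_\star}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

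\title{Vectorial Allen--Cahn asymptotics for wells of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider bounded-energy Neumann critical points of the vectorial Allen--Cahn functional in dimension $n\ge2$, for potentials that vanish non-degenerately on finitely many closed manifolds of arbitrary dimension. For such wells clearing-out is false, and the gradient energy need not concentrate. We prove that the limiting potential energy is nevertheless carried by a countably $(n-1)$-rectifiable set, up to the boundary. Bethuel's discrepancy relations hold on this set, and its tangential stress balances a bulk stress of harmonic-map type. Clearing-out is replaced by a sharp logarithmic inequality between the potential energy and the total energy. This inequality follows from an estimate on thin sets for divergence-measure tensors with no ellipticity bound, which we prove by an anisotropic stochastic localization.
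\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded smooth domain. For $\eps\in(0,1]$ and $u:\Omega\to\R^k$, set
\[
 \cE_\eps(u;\Omega):=\int_\Omega e_\eps(u)\dd x,\qquad
 e_\eps(u):=\frac\eps2|\nabla u|^2+\frac1\eps V(u).
\]
The potential $V\ge0$ vanishes on a union $\cN$ of closed manifolds, called the wells. Wells of positive dimension appear whenever the model has a continuous symmetry. Examples are the isotropic--nematic transition ($\cN=\{0\}\cup\mathbb{RP}^2$), the matrix Allen--Cahn equation ($\cN$ an orthogonal group), immiscible condensates (two circles), and the Ginzburg--Landau model (one circle).

For scalar double wells, Hutchinson and Tonegawa \cite{HT} proved that bounded-energy critical points converge to stationary integral varifolds. Li, Parise and Sarnataro \cite{LPS} carried this result to a Neumann boundary. Both proofs use a monotonicity formula derived from Modica's inequality, which fails for systems. Bethuel \cite{B} overcame this failure when $n=2$ and $\cN$ is finite. He proved a clearing-out theorem and showed that the limiting potential energy is a stationary rectifiable varifold. Dai, Fu, Wang and Wang obtained the boundary version \cite{DFWW} and studied the planar flow \cite{DFWW2}. Equipartition of energy can fail in this setting \cite{BLO}.

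Wells of positive dimension go back to Rubinstein, Sternberg and Keller \cite{RSK}. Lin, Pan and Wang \cite{LPW} analyzed minimizers. The gradient flow has been treated for well-prepared data near a smooth limiting interface; see \cite{FLWZ,Liu}. We know of no structure theorem for general bounded-energy critical points with such wells, even in the plane. This paper gives one in every dimension.

\subsection{Setting and main results}

\begin{assum}\label{ass}
The potential $V\in C^\infty(\R^k;[0,\infty))$ has the following properties.
\begin{enumerate}
\item $\cN:=V^{-1}(0)$ is the disjoint union of closed connected smooth submanifolds $\cN_1,\dots,\cN_q$, $q\ge1$. Their dimensions are arbitrary, and points are allowed.
\item At each point of $\cN$, the Hessian $D^2V$ is positive definite on the normal space.
\item There is $R_\infty$ such that $y\cdot\nabla V(y)>0$ for $|y|\ge R_\infty$.
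\end{enumerate}
\end{assum}

We study solutions $u\in C^2(\overline\Omega;\R^k)$ of
\begin{equation}\label{eq:AC}
 -\eps\Delta u+\eps^{-1}\nabla V(u)=0\ \text{ in }\Omega,\qquad
 \partial_{\nn_\Omega}u=0\ \text{ on }\partial\Omega,
\end{equation}
where $\nn_\Omega$ is the outer normal. To $u$ we attach the measures
\[
 \nu_\eps:=e_\eps(u)\dd x,\quad \zeta_\eps:=\eps^{-1}V(u)\dd x,\quad
 \mu_\eps:=\eps(\partial_iu\cdot\partial_ju)_{i,j}\dd x,\quad T_\eps:=\nu_\eps I-\mu_\eps ,
\]
all extended by zero outside $\Omega$.

\begin{thm}[Rectifiability and stress balance]\label{thm:main}
Let $V$ satisfy Assumption~\ref{ass}, let $\eps_j\downarrow0$, and let $u_j$ solve \eqref{eq:AC} with $\eps=\eps_j$ and $\cE_{\eps_j}(u_j;\Omega)\le E_0$. Along a subsequence, $\nu_{\eps_j},\zeta_{\eps_j},\mu_{\eps_j}$ converge weakly star on $\overline\Omega$ to $\nu_\star,\zeta_\star,\mu_\star$, and there is a countably $(n-1)$-rectifiable Borel set $\Sst\subset\overline\Omega$ with the properties below. The constants $c,C>0$ depend only on $V$ and $\Omega$.
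\begin{enumerate}
\item The whole potential measure is carried by $\Sst$:
\[
 \zeta_\star=\Theta\,\cH^{n-1}\llcorner\Sst,\qquad
 \nu_\star\llcorner\Sst=e\,\cH^{n-1}\llcorner\Sst,\qquad
 \mu_\star\llcorner\Sst=m\,\cH^{n-1}\llcorner\Sst .
\]
Almost everywhere on $\Sst$, we have $0<\Theta\le e$ and $\Theta\log(2+1/\Theta)\le Ce$.
\item There is a finite-perimeter partition $(E_\alpha)_{\alpha=1}^q$ of $\Omega$ with $\dist(u_j,\cN_\alpha)\to0$ in $L^1(E_\alpha)$. Almost every point of $\Omega\cap\partial^*E_\alpha$ lies in $\Sst$ and satisfies $\Theta\ge c$.
\item Let $\nn$ be an approximate unit normal to $\Sst$, and put $P:=I-\nn\otimes\nn$ and $A:=eI-m$. Almost everywhere on $\Sst$,
\begin{equation}\label{eq:disc}
 m\nn=e\nn,\qquad 2\Theta=\nn\cdot m\nn-\tr(PmP),\qquad 2\Theta P\le A\le eP .
\end{equation}
\item Put $\mu^b:=\mu_\star\llcorner(\overline\Omega\setminus\Sst)$ and $T^b:=\frac12(\tr\mu^b)I-\mu^b$. For every $X\in C^1(\overline\Omega;\R^n)$ tangent to $\partial\Omega$,
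\begin{equation}\label{eq:balance}
 \int_{\Sst}A:DX\dd\cH^{n-1}+\int_{\overline\Omega}DX:\mathrm dT^b=0 .
\end{equation}
\item If $n=2$, then $A=2\Theta P$, and $T^b$ is trace-free and absolutely continuous. The density $\Phi\in L^1(\Omega;\mathbb C)$ of $T^b_{11}-\mathrm iT^b_{12}$ is holomorphic in $\Omega\setminus\supp\zeta_\star$.
\end{enumerate}
\end{thm}

\begin{rem}
Three comments describe the scope of the theorem.
\begin{enumerate}
\item For $n=2$ and finite $\cN$ one has $T^b=0$, by Corollary~\ref{cor:finite}. Then \eqref{eq:disc} and \eqref{eq:balance} are the discrepancy relations and the free-boundary stationarity of \cite{B,DFWW}.
\item Wells of positive dimension behave differently. There is no clearing-out threshold (Section~\ref{sec:street}), and $T^b$ can bend the interface (Section~\ref{sec:circle}).
\item We do not assert that $\Sst$ is closed, that $e$ is bounded, or that $A$ is a multiple of $P$ when $n\ge3$.
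\end{enumerate}
\end{rem}

The substitute for clearing-out holds at fixed $\eps$ and needs no energy bound.

\begin{thm}[Sharp potential estimate]\label{thm:pot}
There is $C=C(V,\Omega)$ such that every solution of \eqref{eq:AC} satisfies
\begin{equation}\label{eq:global}
 \zeta_\eps(\Omega)\log\Big(2+\frac1{\zeta_\eps(\Omega)}\Big)\le C\,\cE_\eps(u;\Omega).
\end{equation}
Moreover, for $x\in\overline\Omega$ and $\eps\le r\le1$,
\begin{equation}\label{eq:local}
 \zeta_\eps(B_r(x))\le C\left[\frac1{\log\big(2+r^{n-1}/\zeta_\eps(B_{2r}(x))\big)}+\frac\eps r\right]\nu_\eps(B_{2r}(x)).
\end{equation}
\end{thm}

\begin{rem}
In the Ginzburg--Landau normalization $\mathcal F:=\cE_\eps/\eps$, estimate \eqref{eq:global} gives
\[
 \int_\Omega\frac{V(u)}{\eps^2}\dd x\le\frac{C\mathcal F}{\log(2+1/(\eps\mathcal F))}.
\]
For the planar Ginzburg--Landau model, estimates of this type come from the Pohozaev ball construction of Sandier and Serfaty \cite[Chapter~5]{SS}. In higher dimensions, potential bounds in the regime $\mathcal F=O(|\log\eps|)$ appear in \cite{BBO} for the circle and in \cite{CFW} for three-dimensional minimizers. Theorem~\ref{thm:pot} covers all solutions, all wells, and all energies up to the interfacial scale $\mathcal F\sim1/\eps$. Section~\ref{sec:street} shows that the logarithm in \eqref{eq:local} is optimal over this range.
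\end{rem}

Both theorems rest on an estimate for divergence-measure tensors. Let $\cK$ be the set of symmetric $n\times n$ matrices whose two smallest eigenvalues have a non-negative sum. Equivalently, their trace on every $2$-plane is non-negative. Thus $\cK$ is a closed convex cone containing all positive semidefinite matrices.

\begin{thm}[Logarithmic estimate on thin sets]\label{thm:thin}
Let $T$ be a finite, compactly supported, symmetric matrix-valued measure on $\R^n$ whose divergence is a finite measure. Let $\zeta\ge0$ be a finite measure such that $T-\zeta I$ takes values in $\cK$. If a Borel set $K$ lies in a ball of radius $r$ and is covered by $N$ balls of radius $\eps\le r$, then
\[
 \zeta(K)\,\log\frac{r^{n-1}}{N\eps^{n-1}}\le C(n)\big(|T|(\R^n)+r\,|\diver T|(\R^n)\big).
\]
\end{thm}

The closest result is due to De Philippis, Gennaioli, Pigati and Rindler \cite{DGPR}, who build on the heat-flow method of \cite{GR}; see also \cite{FT}. They obtain power-type bounds when the tensor takes values in a \emph{compact} convex set of matrices of large rank. That uniformly elliptic situation corresponds to isolated wells. In Theorem~\ref{thm:thin} there is no bound on $|T|/\zeta$, and $\cK$ contains matrices of rank $n-2$, such as the stress of a vortex filament.

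We record two consequences.

\begin{cor}[Gradient flows]\label{cor:flow}
Let $u_j$ be classical Neumann solutions of $\partial_tu=\Delta u-\eps_j^{-2}\nabla V(u)$ whose initial data have supremum norm and energy at most $E_0$. For almost every $t>0$, Theorem~\ref{thm:main} holds for a subsequence of $u_j(\cdot,t)$, with three changes. The right-hand side of \eqref{eq:balance} becomes $\int H\cdot X\dd\nu_\star$ for some $H\in L^2(\nu_\star;\R^n)$, the function $\Phi$ need not be holomorphic, and $c,C$ also depend on $E_0$.
\end{cor}

\begin{cor}[Isolated wells]\label{cor:finite}
If $\cN$ is finite in Theorem~\ref{thm:main}, then $\nu_\star\le C\zeta_\star$ and $T^b=0$. One may take $\Sst=\supp\nu_\star$, and $\zeta_\star(B_r(x))\ge cr^{n-1}$ for $x\in\Sst$ and $r\le1$.
\end{cor}

\subsection{Difficulties and strategies}

The arguments of \cite{B,DFWW} use circles to separate the plane, and they use the comparison $\nu_\star\le C\zeta_\star$. The first tool is unavailable for $n\ge3$. The second is false when a well has positive dimension, because $u$ may oscillate along that well. The proof has four parts.

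\paragraph{1. Reduction to a cone condition.}
The measure $T_\eps-\zeta_\eps I$ always takes values in $\cK$. The Neumann traction is a finite measure controlled by the energy, so no reflection is needed at the boundary.

\paragraph{2. Localization along a fixed hyperplane.}
We write a Gaussian as a random mixture of narrower Gaussians and follow the local average $M$ of $T/\zeta$. This is Eldan's stochastic localization \cite{E}, combined with F\"ollmer's entropy formula \cite{Fo}. The use of entropy to detect thin sets comes from \cite{GR,DGPR}. While $M$ stays near a fixed matrix, we localize in the $n-1$ directions where that matrix is invertible, in the spirit of the projection arguments of \cite{ADHR,DP}. The equation bounds the entropy produced in such a stage by a constant, however long the stage lasts.

\paragraph{3. Adapting the shape.}
We stretch the Gaussians according to $(I+M^2)^{1/2}$, which removes the dependence on ellipticity. A single convex function of linear growth controls both the number of stages and the cost of changing shape. This makes Theorem~\ref{thm:thin} linear in $|T|$, and hence sharp.

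\paragraph{4. From thin sets to interfaces.}
A target-space multiplier shows that little potential energy lies near the wells. The remainder lies on a set to which Theorem~\ref{thm:thin} applies. In the limit, $\zeta_\star$ has positive upper $(n-1)$-density almost everywhere, and the structure theorem of \cite{ADHR} gives rectifiability. A related use of structure theorems in the plane appears in \cite{DFWW2}.

\subsection{Organization of this paper}
Section~\ref{sec:prelim} contains the PDE lemmas. Theorems~\ref{thm:thin}, \ref{thm:pot} and \ref{thm:main} are proved in Sections~\ref{sec:thin}, \ref{sec:pot} and \ref{sec:main}, respectively. The last two sections each end with an example.

\subsection{Notations and conventions}
For matrices, $|\cdot|$ is the Hilbert--Schmidt norm, $A:B=\tr(A^TB)$, and inequalities are between quadratic forms. Divergences are taken row by row. We write $d:=\dist(\cdot,\cN)$, and $\mathcal I^\ell$ is the $\ell$-dimensional integral-geometric measure. Constants in Section~\ref{sec:thin} depend only on $n$. Elsewhere they may also depend on $V$, $\Omega$ and the number $\Lambda$ in \eqref{eq:forced}.

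\section{Preliminaries}\label{sec:prelim}

To treat critical points and flows together, we consider $u\in C^2(\overline\Omega;\R^k)$ with
\begin{equation}\label{eq:forced}
 -\eps\Delta u+\eps^{-1}\nabla V(u)=g,\qquad \partial_{\nn_\Omega}u=0,\qquad |u|+\eps|\nabla u|\le\Lambda,
\end{equation}
and we put $\omega_\eps:=|g||\nabla u|\dd x$. Solutions of \eqref{eq:AC} satisfy \eqref{eq:forced} with $g=0$ and $\Lambda=\Lambda(V,\Omega)$. Indeed, the maximum principle and Hopf's lemma give $|u|\le R_\infty$. The gradient bound then follows from the Neumann $W^{2,p}$ estimates at scale $\eps$.

\subsection{The stress--energy tensor up to the boundary}

\begin{lem}\label{lem:stress}
The measure $T_\eps-\zeta_\eps I$ takes values in $\cK$, and $|T_\eps|\le C\nu_\eps$. For $X\in C^1(\overline\Omega;\R^n)$,
\begin{equation}\label{eq:inner}
 \int DX:\mathrm dT_\eps=\int_{\partial\Omega}e_\eps(u)\,X\cdot\nn_\Omega\dd\cH^{n-1}-\int_\Omega g\cdot(X\cdot\nabla)u\dd x .
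\end{equation}
For $0\le\varphi\in C^1(\overline\Omega)$,
\begin{equation}\label{eq:div}
 |\diver(\varphi T_\eps)|(\R^n)\le C\int(|\nabla\varphi|+\varphi)\dd\nu_\eps+C\int\varphi\dd\omega_\eps .
\end{equation}
\end{lem}

\begin{proof}
We have $T_\eps-\zeta_\eps I=\frac12(\tr\mu_\eps)I-\mu_\eps$ with $\mu_\eps\ge0$. The trace of this matrix on a $2$-plane equals the trace of $\mu_\eps$ on the orthogonal complement, which is non-negative. The bound on $|T_\eps|$ is clear.

The density of $T_\eps$ satisfies $\partial_j(T_\eps)_{ij}=g\cdot\partial_iu$ in $\Omega$ and $T_\eps\nn_\Omega=e_\eps(u)\nn_\Omega$ on $\partial\Omega$. This gives \eqref{eq:inner}. Taking for $X$ the product of $\varphi$ with a smooth extension of $\nn_\Omega$ bounds $\int_{\partial\Omega}\varphi\,e_\eps(u)$ by the right-hand side of \eqref{eq:div}. Finally, apply \eqref{eq:inner} to $\varphi X$ with $|X|\le1$.
\end{proof}

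\subsection{Potential geometry and target-space multipliers}

Fix $\delta_0\in(0,1)$ so small that the closed $2\delta_0$-neighborhoods of the wells are disjoint, that $d^2$ is smooth on them, and that there
\[
 cd^2\le V\le Cd^2,\qquad \nabla V\cdot\nabla d^2\ge cd^2,\qquad D^2d\ge-CI\quad\text{where }d>0 .
\]
By compactness, $V\ge cd^2$ on $\{|y|\le\Lambda\}$. Fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\delta_0]$ and $\chi=0$ on $[2\delta_0,\infty)$. The next lemma adapts the multipliers of \cite{B}.

\begin{lem}\label{lem:near}
For $0<\delta\le\delta_0$ and $0\le\varphi\in C^1(\overline\Omega)$,
\begin{equation}\label{eq:near}
 \int_{\{d(u)\le\delta\}}\varphi\dd\zeta_\eps\le C\int(\delta\varphi+\eps|\nabla\varphi|)\dd\nu_\eps+C\int_\Omega\varphi|g|\sqrt{V(u)}\dd x .
\end{equation}
If $\cN$ is finite and $g=0$, then $\int\varphi\dd\nu_\eps\le C\int\varphi\dd\zeta_\eps+C\eps\int|\nabla\varphi|\dd\nu_\eps$.
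\end{lem}

\begin{proof}
Let $\psi(s):=\chi(s)\delta s/\sqrt{s^2+\delta^2}$. The field $Y:=\psi(d)\nabla d$ is smooth, because $\psi(s)/s$ is a smooth function of $s^2$. Since $0\le\psi\le\min\{s,\delta\}$ and $\psi'\ge-C\delta$,
\[
 DY=\psi'\,\nabla d\otimes\nabla d+\psi\,D^2d\ge-C\delta I,\qquad |Y|\le C\sqrt V .
\]
Also $Y\cdot\nabla V\ge0$ everywhere, and $Y\cdot\nabla V\ge cV$ on $\{d\le\delta\}$. Testing \eqref{eq:forced} with $\varphi Y(u)$ gives
\[
 \int\varphi\Big[\eps\,\partial_iu\cdot DY(u)\partial_iu+\frac{(Y\cdot\nabla V)(u)}\eps\Big]
 =\int\varphi\,g\cdot Y(u)-\eps\int\partial_i\varphi\,\partial_iu\cdot Y(u).
\]
As $|\nabla u|\sqrt{V(u)}\le e_\eps(u)$, we obtain \eqref{eq:near}.

If $\cN$ is finite, use $\psi(s)=s\chi(s)$ instead. Then $DY$ is bounded and equals $I$ on $\{d\le\delta_0\}$. On $\{d(u)>\delta_0\}$ we have $\eps|\nabla u|^2\le\Lambda^2/\eps\le CV(u)/\eps$. The same identity gives the last assertion.
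\end{proof}

\subsection{The structure theorem}

\begin{thm}[{\cite[Theorem 1.3]{ADHR}}]\label{thm:ADHR}
Let $T$ be a finite matrix-valued measure on $\R^n$ whose divergence is a finite measure, and let $1\le\ell\le n$. If $E$ is a Borel set with $\mathcal I^\ell(E)=0$, then $\mathrm dT/\mathrm d|T|$ has rank less than $\ell$ at $|T|$-almost every point of $E$.
\end{thm}

This is the cited theorem for the operator $(T,w)\mapsto\diver T-w$. Its $\ell$-wave cone consists of the pairs whose matrix component has a kernel meeting every $\ell$-plane non-trivially, that is, has rank less than $\ell$.

\section{The logarithmic estimate on thin sets}\label{sec:thin}

Let $0<\eps<1$. Consider a bounded function $f>0$ and a bounded continuous symmetric matrix field $F$ on $\R^n$ such that
\begin{equation}\label{eq:fF}
 \log f\text{ is }\eps^{-1}\text{-Lipschitz},\qquad \diver F=0,\qquad F/f\in I+\cK .
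\end{equation}
A \emph{state} is a pair $\sigma=(y,\Gamma)$ with $y\in\R^n$ and $\Gamma$ positive definite. Let $\gamma_\sigma$ be the Gaussian density with mean $y$ and covariance $\Gamma$, and define
\begin{gather*}
 Z(\sigma):=\int f\gamma_\sigma\dd x,\qquad \av{w}_\sigma:=\frac1{Z(\sigma)}\int wf\gamma_\sigma\dd x,\\
 M(\sigma):=\av{F/f}_\sigma,\qquad Q(\sigma):=\av{|\Gamma^{-1/2}(x-y)|^2}_\sigma .
\end{gather*}
By convexity, $M(\sigma)\in I+\cK$. In particular, \emph{at least $n-1$ eigenvalues of $M(\sigma)$ are at least $1$}.

\begin{prop}[Entropy bound]\label{prop:entropy}
Let $\sigma_0:=(0,I)$ and $L:=\av{|F/f|}_{\sigma_0}\ge1$. Then
\[
 \av{\log f}_{\sigma_0}-\log Z(\sigma_0)\le\log\frac1\eps+C\big(L+Q(\sigma_0)\big).
\]
\end{prop}

\subsection{Gaussian splittings}

A \emph{splitting} of $\sigma$ is a random state $\sigma'$, defined under a probability $\W$, such that $\E_\W\gamma_{\sigma'}=\gamma_\sigma$ pointwise. Then $\PP:=(Z(\sigma')/Z(\sigma))\W$ is again a probability. The symbol $\E$ always refers to $\PP$. From the definitions,
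\begin{equation}\label{eq:mart}
 \E\av w_{\sigma'}=\av w_\sigma,\qquad \E\frac1{Z(\sigma')}=\frac1{Z(\sigma)} .
\end{equation}
Successive splittings compose to a splitting, and the tilted probabilities compose with them. If $0<\Gamma'\le\Gamma$ is deterministic, the \emph{plain splitting} to covariance $\Gamma'$ is $\sigma'=(y',\Gamma')$, where $y'\sim N(y,\Gamma-\Gamma')$ under $\W$.

\begin{lem}\label{lem:plain}
For a plain splitting with $\Gamma'\le\beta\Gamma$, $\beta\le1$,
\[
 \E\log Z(\sigma')\le\log Z(\sigma)+\frac12\log\frac{\det\Gamma}{\det\Gamma'}+\frac12Q(\sigma),\qquad
 \E Q(\sigma')\le n+\beta Q(\sigma).
\]
\end{lem}

\begin{proof}
The entropy of $f\gamma_{\sigma'}/Z(\sigma')$ relative to $f\gamma_\sigma/Z(\sigma)$ is non-negative. Hence
\[
 \log\frac{Z(\sigma')}{Z(\sigma)}\le\Big\langle\log\frac{\gamma_{\sigma'}}{\gamma_\sigma}\Big\rangle_{\sigma'}
 \le\frac12\log\frac{\det\Gamma}{\det\Gamma'}+\frac12\av{|\Gamma^{-1/2}(x-y)|^2}_{\sigma'} .
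\]
Taking expectations and using \eqref{eq:mart} gives the first bound.

Given $\sigma'$, draw a point $\mathbf x$ with density $f\gamma_{\sigma'}/Z(\sigma')$. Under $\PP$, the point $\mathbf x$ has density $f\gamma_\sigma/Z(\sigma)$. Conditionally on $\mathbf x$, the vector $\mathbf x-y'$ is Gaussian with mean $\Gamma'\Gamma^{-1}(\mathbf x-y)$ and covariance $\Gamma'-\Gamma'\Gamma^{-1}\Gamma'\le\Gamma'$. Since $\Gamma^{-1}\Gamma'\Gamma^{-1}\le\beta\Gamma^{-1}$, the second bound follows.
\end{proof}

\subsection{A convex function adapted to degenerate stresses}

For symmetric matrices $M$ and $A$, set
\[
 G(M):=(I+M^2)^{1/2},\qquad \|A\|_M:=|G(M)^{-1/2}AG(M)^{-1/2}| .
\]
Let $\phi(s):=\int_0^s\arctan t\dd t$ and $h(M):=\tr\phi(M)$. Then $0\le h(M)\le C|M|$, and $\nabla h(M)=\arctan M$ is bounded. Write
\[
 \mathcal D(M',M):=h(M')-h(M)-\nabla h(M):(M'-M).
\]
For positive definite $G,G'$, let $\Delta(G,G')$ be the least $t\ge0$ with $e^{-t}G\le G'\le e^tG$.

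\begin{lem}\label{lem:breg}
The function $h$ is convex, and
\begin{gather}
 \|M'-M\|_M\ge\tfrac14\quad\Longrightarrow\quad\mathcal D(M',M)\ge\tfrac1{50},\label{eq:breg1}\\
 \Delta(G(M),G(M'))\le1+2\mathcal D(M',M).\label{eq:breg2}
\end{gather}
\end{lem}

\begin{proof}
Work in an eigenbasis of $M$, with eigenvalues $\lambda_i=\tan\alpha_i$, $|\alpha_i|<\pi/2$. The derivative of a matrix function multiplies $A_{ij}$ by the divided difference at $(\lambda_i,\lambda_j)$ \cite[Theorem~V.3.3]{Bh}. For $\arctan$, this divided difference is
\[
 \cos\alpha_i\cos\alpha_j\,\frac{\alpha_i-\alpha_j}{\sin(\alpha_i-\alpha_j)}\ge(1+\lambda_i^2)^{-1/2}(1+\lambda_j^2)^{-1/2}.
\]
For $\sqrt{1+s^2}$, it has modulus at most $1$. Therefore
\[
 D^2h(M)[A,A]\ge\|A\|_M^2,\qquad \|DG(M)[A]\|_M\le\|A\|_M .
\]
Now let $A:=M'-M\ne0$, $G_s:=G(M+sA)$ and $a(s):=\|A\|_{M+sA}$. The two inequalities give $-aG_s\le\dot G_s\le aG_s$ and
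\[
 \mathcal D(M',M)\ge\int_0^1(1-s)a^2\dd s,\qquad \Delta(G_0,G_1)\le\int_0^1a\dd s .
\]
Differentiating $a^2=\tr(G_s^{-1}AG_s^{-1}A)$ gives $|(a^2)'|\le2a^3$. Thus $1/a$ is $1$-Lipschitz.

If $a(0)\ge1/4$, then $a\ge1/5$ on $[0,1]$, which proves \eqref{eq:breg1}. For \eqref{eq:breg2}, let $s_0$ be the first $s$ with $2(1-s)a(s)\le1$. On $[0,s_0]$ we have $a\le2(1-s)a^2$. If $s_0<1$, then $1/a\ge1-s_0$ on $[s_0,1]$, so $\int_{s_0}^1a\le1$.
\end{proof}

\subsection{One stage of localization}

\begin{lem}\label{lem:stage}
Let $M_*\in I+\cK$, $G:=G(M_*)$, $\sigma=(y,2r^2G)$ and $\rho_*\in(0,1)$. There is a splitting $\sigma'=(y',\rho^2r^2G)$ of $\sigma$, with random $\rho\in[\rho_*,1]$, such that
\begin{align}
 \E\log(\rho Z(\sigma'))&\le\log Z(\sigma)+C_1(1+Q(\sigma)),\label{eq:st1}\\
 \E Q(\sigma')&\le C_1(1+Q(\sigma)),\label{eq:st2}\\
 \E\mathcal D(M(\sigma'),M_*)&\ge\tfrac1{50}\PP(\rho>\rho_*).\label{eq:st3}
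\end{align}
Here $C_1\ge1$ depends only on $n$.
\end{lem}

\begin{proof}
\emph{Step 1: normalization.}
Choose an orthogonal $O$ that diagonalizes $M_*$ with the smallest eigenvalue last. Substitute $x=y+rG^{1/2}O\tilde x$, and replace $F$ and $M_*$ by their images under $A\mapsto O^TG^{-1/2}AG^{-1/2}O$. The new $F$ is divergence-free in the new variable. The quantities $Z$ and $Q$ are unchanged, and $\|M-M_*\|_{M_*}$ becomes $|M-M_*|$. We drop the tildes. Now $\sigma=(0,2I)$, and $M_*$ is diagonal with its first $n-1$ entries at least $1/\sqrt2$. Write $x=(\hat x,x_n)$.

Under $\W$, let $y_s$ be a standard Brownian motion started from $y_0\sim N(0,\diag(1,\dots,1,0))$. Put
\[
 \sigma_s:=\big(y_s,\ (1-s)I+\mathbf e_n\otimes\mathbf e_n\big),\qquad 0\le s\le s_*:=1-\rho_*^2 .
\]
For fixed $s$, this is a plain splitting of $\sigma$. For fixed $x$, the process $\gamma_{\sigma_s}(x)$ is a bounded $\W$-martingale, so stopping it also produces a splitting. Write $M_s:=M(\sigma_s)$, and set
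\[
 \tau:=s_*\wedge\inf\{s:|M_s-M_*|\ge\tfrac14\},\qquad \rho:=\sqrt{1-\tau}.
\]

\emph{Step 2: entropy production.}
As functions of $(y,s)$, both $Z$ and $ZM$ solve $(\partial_s+\frac12\Delta_y)w=0$. The field $b:=\nabla_y\log Z$ is bounded, since $\log f$ is Lipschitz. By the formulas of Girsanov and It\^o, there is a $\PP$-Brownian motion $W$ with
\[
 \mathrm dy_s=b\dd s+\mathrm dW,\qquad \mathrm d\log Z=\tfrac12|b|^2\dd s+b\cdot\mathrm dW,\qquad \mathrm dM_s=\partial_iM\dd W^i .
\]
Since $|M_\tau-M_0|\le1/2$, we have $\E\int_0^\tau|\nabla M|^2\dd s\le1/4$.

The field $ZM$ is a convolution of $F$, so $Mb=-\diver M$. For $s<\tau$ this gives
\[
 \frac{|\hat b|}{\sqrt2}\le|M_*b|\le\sqrt n\,|\nabla M|+\frac14\big(|\hat b|+|b_n|\big),
\]
and hence $|b|\le C(|\nabla M|+|b_n|)$. Next, $b_n=\av{x_n-y_{s,n}}_{\sigma_s}/(2-s)$, so $b_n^2\le Q(\sigma_s)$. By Lemma~\ref{lem:plain},
\begin{equation}\label{eq:bn}
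 \E\int_0^{s_*}b_n^2\dd s\le n+Q(\sigma).
\end{equation}
Applying Lemma~\ref{lem:plain} also at $s=0$, we conclude that
\begin{equation}\label{eq:H}
 \mathsf H:=\E\log\frac{Z(\sigma_\tau)}{Z(\sigma)}\le C(1+Q(\sigma)).
\end{equation}

\emph{Step 3: the second moment at the stopping time.}
We claim that
\begin{equation}\label{eq:Qtau}
 \E Q(\sigma_\tau)\le C(1+Q(\sigma)).
\end{equation}
By \eqref{eq:mart}, $\E\av{|x|^2}_{\sigma_\tau}=2Q(\sigma)$. Since $y_{\tau,n}=\int_0^\tau b_n\dd s+W^n_\tau$, estimate \eqref{eq:bn} gives $\E y_{\tau,n}^2\le C(1+Q(\sigma))$. These two bounds control the contribution of the last coordinate to $Q(\sigma_\tau)$.

It remains to estimate $\hat Q:=\rho^{-2}\av{|\hat x-\hat y_\tau|^2}_{\sigma_\tau}$. We compare it with a maximal function, following an idea of \cite{BGS}. Let $\pi$ be the law of $\hat x$ under the probability density $f\gamma_\sigma/Z(\sigma)$. Let $\pi^*$ be its Hardy--Littlewood maximal function on $\R^{n-1}$. We have
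\[
 e^{-|x|^2/4}=C\gamma_\sigma(x),\qquad \gamma_{\sigma_\tau}(x)\le\rho^{1-n}e^{-|\hat x-\hat y_\tau|^2/(2\rho^2)} .
\]
Jensen's inequality for $\av\cdot_{\sigma_\tau}$ therefore gives
\[
 \frac{\hat Q-\av{|x|^2}_{\sigma_\tau}}4\le\log\left(C\,\frac{Z(\sigma)}{Z(\sigma_\tau)}\int\rho^{1-n}e^{-|\hat x-\hat y_\tau|^2/(4\rho^2)}\dd\pi(\hat x)\right).
\]
Let $\xi$ be an independent standard Gaussian vector in $\R^{n-1}$, and put $z:=\hat y_\tau+\rho\xi$. Since $|\hat x-\hat y_\tau|^2\ge\frac12|\hat x-z|^2-\rho^2|\xi|^2$, the last integral is at most $Ce^{|\xi|^2/4}\pi^*(z)$.

Because $\sigma_\tau$ is a splitting of $\sigma$, the law of $z$ under $\W$ is $N(0,2I)$. The weak $(1,1)$ inequality gives $\W(\pi^*(z)>t)\le C/t$, so $\E_\W\pi^*(z)^{1/2}\le C$. By Jensen's inequality for $\PP$,
\[
 \tfrac12\E\log\pi^*(z)-\mathsf H=\E\log\frac{\pi^*(z)^{1/2}Z(\sigma)}{Z(\sigma_\tau)}\le\log\E_\W\pi^*(z)^{1/2}\le C .
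\]
Thus $\frac14\E\hat Q\le C+\frac12Q(\sigma)+\mathsf H$. Together with \eqref{eq:H}, this proves \eqref{eq:Qtau}.

\emph{Step 4: the last direction.}
Let $\sigma'$ be the plain splitting of $\sigma_\tau$ to covariance $\rho^2I$. The ratio of determinants is $(1+\rho^2)/\rho^2\le2/\rho^2$. Hence Lemma~\ref{lem:plain}, \eqref{eq:H} and \eqref{eq:Qtau} give \eqref{eq:st1} and \eqref{eq:st2}.

Return to the original coordinates. On $\{\rho>\rho_*\}$ we have $\|M_\tau-M_*\|_{M_*}\ge1/4$. The conditional mean of $M(\sigma')$ given $\sigma_\tau$ is $M_\tau$, and $\mathcal D(\cdot,M_*)$ is convex. So \eqref{eq:st3} follows from \eqref{eq:breg1}.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
We construct random states $\sigma_i=(y_i,r_i^2G_{i-1})$ and numbers $\ell_i\ge\max\{r_i,\eps\}$, starting from $\sigma_0$ with $G_{-1}=I$ and $r_0=\ell_0=1$. Write $Z_i,M_i,Q_i$ for the values of $Z,M,Q$ at $\sigma_i$. Let $\beta:=1/(2C_1)$.

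If $\ell_i>\eps$, put
\[
 G_i:=G(M_i),\qquad \Delta_i:=\Delta(G_{i-1},G_i),\qquad 2r^2:=\beta e^{-\Delta_i}r_i^2 .
\]
Then
\[
 \beta e^{-2\Delta_i}r_i^2G_{i-1}\le2r^2G_i\le\beta r_i^2G_{i-1} .
\]
First make the plain splitting of $\sigma_i$ to covariance $2r^2G_i$. Then apply Lemma~\ref{lem:stage} with $M_*=M_i$ and $\rho_*=\eps/\ell_i$, choosing the eigenbasis measurably. Call the result $\sigma_{i+1}$, and set $r_{i+1}:=\rho r$ and $\ell_{i+1}:=\rho\ell_i$. Stop at the first index $J$ with $\ell_J=\eps$.

Let $\E_i$ and $\PP_i$ denote conditioning on the construction up to $\sigma_i$. On $\{i<J\}$ we have $\E_iM_{i+1}=M_i$, and Lemmas~\ref{lem:plain} and~\ref{lem:stage} give
\begin{align}
 \E_ih(M_{i+1})-h(M_i)&=\E_i\mathcal D(M_{i+1},M_i)\ge\tfrac1{50}\PP_i(J>i+1),\label{eq:it1}\\
 \E_iQ_{i+1}&\le C+\tfrac12Q_i,\label{eq:it2}\\
 \E_i\log(\ell_{i+1}Z_{i+1})&\le\log(\ell_iZ_i)+C(1+\Delta_i+Q_i).\label{eq:it3}
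\end{align}
By Jensen's inequality and \eqref{eq:mart}, $\E h(M_{i\wedge J})\le\av{h(F/f)}_{\sigma_0}\le CL$. Summing \eqref{eq:it1} yields
\[
 \E\sum_{i<J}\mathcal D(M_{i+1},M_i)\le CL,\qquad \E J\le CL .
\]
In particular, $J$ is finite almost surely. We have $\Delta_0\le|M_0|\le L$, and \eqref{eq:breg2} bounds $\Delta_i$ for $i\ge1$. Summing \eqref{eq:it2} as well, we find
\begin{equation}\label{eq:sums}
 \E\sum_{i<J}\Delta_i\le CL,\qquad \E\sum_{i\le J}Q_i\le2Q_0+CL .
\end{equation}
The variables $\log Z_{i\wedge J}$ are uniformly integrable, because $Z\le\sup f$ and $\E(1/Z_{i\wedge J})=1/Z_0$. Hence \eqref{eq:it3} gives
\[
 \E\log Z_J\le\log Z_0+\log\frac1\eps+C(L+Q_0).
\]

Since $G_{J-1}\ge I$, we can make a final plain splitting of $\sigma_J$ to a state $\bar\sigma=(\bar y,r_J^2I)$. We have $\log\det G_{J-1}\le n\sum_{i<J}\Delta_i$. By Lemma~\ref{lem:plain} and \eqref{eq:sums},
\begin{equation}\label{eq:end}
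 \E\big[\log Z(\bar\sigma)+Q(\bar\sigma)\big]\le\log Z_0+\log\frac1\eps+C(L+Q_0).
\end{equation}
As $r_J\le\eps$, the Lipschitz bound in \eqref{eq:fF} and Jensen's inequality give
\[
 \av{\log f}_{\bar\sigma}\le\log f(\bar y)+Q(\bar\sigma)^{1/2},\qquad \log f(\bar y)\le\log Z(\bar\sigma)+\sqrt n .
\]
Finally, $\log f$ is bounded above. So \eqref{eq:mart} and Fatou's lemma give $\av{\log f}_{\sigma_0}\le\E\av{\log f}_{\sigma_J}=\E\av{\log f}_{\bar\sigma}$. The proposition now follows from \eqref{eq:end}.
\end{proof}

\subsection{Completion of Theorem~\ref{thm:thin}}

After translation and scaling, $r=1$ and $K\subset\overline B_1$. We may assume $\eps<1$ and $\zeta(K)>0$. Since $I\in\cK$, we may replace $\zeta$ by $\zeta\llcorner K$.

We first remove the divergence by attaching rays. Write $\diver T=v\,|\diver T|$ with $|v|=1$, and define
\[
 R:=\int v(x)\otimes v(x)\ \cH^1\llcorner\{x-sv(x):s\ge0\}\dd|\diver T|(x).
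\]
Integration along each ray gives $\int DX:\mathrm dR=\int X\cdot\mathrm d(\diver T)$ for test fields $X$. Hence $\diver(T+R)=0$. Moreover $R$ is positive semidefinite, so $T+R-\zeta I$ takes values in $\cK$.

Let $k_\eps(x):=c\,\eps^{-n}e^{-|x|/\eps}$ have integral one. Then $f:=\zeta*k_\eps$ and $F:=(T+R)*k_\eps$ are bounded and continuous, and they satisfy \eqref{eq:fF}. Put $\gamma:=\gamma_{\sigma_0}\le1$. The function $\gamma*k_\eps$ is bounded, is at least $c$ on $\overline B_1$, and has integral at most $C$ along every line. Therefore
\[
 Z(\sigma_0)\ge c\,\zeta(K),\qquad Q(\sigma_0)\le C,\qquad L\le C\,\frac{|T|(\R^n)+|\diver T|(\R^n)}{\zeta(K)} .
\]

Let $x_1,\dots,x_N$ be the centres of the covering balls. Consider the probability densities $p:=f\gamma/Z(\sigma_0)$ and $\bar p:=N^{-1}\sum_ik_\eps(\cdot-x_i)$. Since $\gamma\le1$ and relative entropy is non-negative,
\[
 \av{\log f}_{\sigma_0}-\log Z(\sigma_0)\ge\int p\log p\ge\int p\log\bar p\ge\log\frac c{N\eps^n}-\frac1\eps\int p(x)\min_i|x-x_i|\dd x .
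\]
The last integral is at most $C\eps$, because $p\le Cf/\zeta(K)$ and $K$ is covered by the balls. Proposition~\ref{prop:entropy} and $L\ge1$ now give $\log(1/(N\eps^{n-1}))\le CL$. Multiplying by $\zeta(K)$ completes the proof.\qed

\section{Potential estimates}\label{sec:pot}

\subsection{Proof of Theorem~\ref{thm:pot}}

Put $R_0:=1+\operatorname{diam}\Omega$. Theorem~\ref{thm:pot} is the case $g=0$ of the next proposition, with $r=R_0$ for \eqref{eq:global}.

\begin{prop}\label{prop:local}
Let $u$ satisfy \eqref{eq:forced}, let $x\in\overline\Omega$, and let $\eps\le r\le R_0$. With balls centred at $x$ and $\theta:=r^{1-n}\zeta_\eps(B_{2r})$,
\[
 \zeta_\eps(B_r)\le C\,\frac{(\nu_\eps+r\omega_\eps)(B_{2r})}{\log(2+1/\theta)}+C\,\frac\eps r\,\nu_\eps(B_{2r})+C\int_{\Omega\cap B_{2r}}|g|\sqrt{V(u)} .
\]
The middle term can be omitted if $r=R_0$. The hypotheses \eqref{eq:forced} are needed only in $\overline\Omega\cap B_{2r}$.
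\end{prop}

\begin{proof}
We may assume $0<\theta<\theta_0$ for a small constant $\theta_0$, since otherwise the claim follows from $\zeta_\eps\le\nu_\eps$. Set
\[
 \delta:=\theta^{1/(2n+4)}\le\delta_0,\qquad K:=\{z\in\Omega\cap B_r:d(u(z))>\delta\}.
\]
Let $x_1,\dots,x_N$ be a maximal $\eps$-separated subset of $K$. The balls $B_\eps(x_i)$ cover $K$. By the gradient bound, $V(u)\ge c\delta^2$ on the sets $\Omega\cap B_{c\delta\eps}(x_i)$. These sets are disjoint, lie in $B_{2r}$, and have volume at least $c(\delta\eps)^n$. Hence $N\delta^{n+2}\eps^{n-1}\le C\theta r^{n-1}$, and so
\[
 N(\eps/r)^{n-1}\le C\theta^{1/2}\le\theta^{1/4}.
\]
Choose $\varphi\in C_c^1(B_{2r};[0,1])$ with $\varphi=1$ on $B_r$ and $|\nabla\varphi|\le2/r$. By Lemma~\ref{lem:stress}, Theorem~\ref{thm:thin} applies to $\varphi T_\eps$ and $\varphi\zeta_\eps$. It gives
\[
 \zeta_\eps(K)\log(1/\theta)\le C(\nu_\eps+r\omega_\eps)(B_{2r}).
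\]
Lemma~\ref{lem:near} bounds $\zeta_\eps(B_r\setminus K)$, and $\delta\le C/\log(1/\theta)$. Adding the two bounds proves the estimate. If $r=R_0$, then $\nabla\varphi=0$ on $\Omega$.
\end{proof}

\subsection{Sharpness and failure of clearing-out}\label{sec:street}

Let $n=k=2$ and $V(y)=\frac14(1-|y|^2)^2$. Fix $L\ge2$ with $\ell:=L\eps\le1/8$. Minimize $\cE_\eps$ on $(0,\ell)\times(0,1)$ subject to $u_1=0$ on $\{x_1=0\}$ and $u_2=0$ on $\{x_2=0\}$. An admissible competitor is
\[
 \frac{w}{\max\{|w|,\eps\}},\qquad w(x):=\big(x_1(1-x_2/\ell)_+,\ x_2\big).
\]
It is constant for $x_2\ge\ell$. On $(0,\ell)^2$ we have $|w|\ge c|x|$ and $|\nabla w|\le C$. So the minimum is at most $C\eps\log L$.

Take a minimizer with $|u|\le1$. Reflect $u_i$ oddly across $\{x_i=0\}$, and use even reflection for every other component and side. This produces a doubly periodic solution on $\R^2$ with $\eps|\nabla u|\le C$. It vanishes at the points $(2j\ell,0)$, $j\in\mathbb Z$. By the gradient bound, each zero contributes at least $c\eps$ to $\zeta_\eps$. Thus
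\[
 \zeta_\eps(B_{1/2})\ge\frac cL,\qquad \nu_\eps(B_1)\le C\,\frac{\log L}L .
\]
Consequently the two sides of the interior estimate \eqref{eq:local}, with $r=1/2$, are comparable for all $2\le L\le1/(8\eps)$.

Now let $\eps\to0$ with $L$ fixed and large. The limit has arbitrarily small energy in $B_1$ and non-zero potential energy in $\overline B_{1/2}$. So no clearing-out threshold exists. Adding dummy variables gives the same conclusions in every dimension.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We argue for solutions $u_j$ of \eqref{eq:forced} with bounded energy and with $\eps_j^{-1}\int|g_j|^2$ bounded. Theorem~\ref{thm:main} is the case $g_j=0$.

By the Cauchy--Schwarz inequality, the measures $\omega_{\eps_j}$ are bounded and $\int|g_j|\sqrt{V(u_j)}=O(\eps_j)$. Pass to a subsequence along which all the measures converge. The limits satisfy
\[
 \mu_\star\ge0,\qquad \nu_\star=\zeta_\star+\tfrac12\tr\mu_\star,\qquad T_\star:=\nu_\star I-\mu_\star=\zeta_\star I+\tfrac12(\tr\mu_\star)I-\mu_\star .
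\]
By \eqref{eq:div} with $\varphi=1$, the divergence of $T_\star$ is a finite measure on $\R^n$. Proposition~\ref{prop:local} gives, for $x\in\supp\zeta_\star$ and $0<r\le1$,
\begin{equation}\label{eq:limit}
 \zeta_\star(B_r(x))\log\Big(2+\frac{r^{n-1}}{\zeta_\star(\overline B_{2r}(x))}\Big)\le C(\nu_\star+r\omega_\star)(\overline B_{2r}(x)).
\end{equation}

\subsection{Positive upper density}\label{sec:dens}

By Besicovitch's differentiation theorem, $\zeta_\star$-almost every $x$ satisfies
\[
 \limsup_{r\to0}\frac{(\nu_\star+\omega_\star)(\overline B_r(x))}{\zeta_\star(\overline B_r(x))}<\infty,\qquad
 \liminf_{r\to0}\frac{\zeta_\star(B_r(x))}{r^n}>0 .
\]
The second property implies $\zeta_\star(B_{3r}(x))\le3^{n+1}\zeta_\star(B_r(x))$ along some sequence $r\to0$. Along that sequence, the logarithm in \eqref{eq:limit} is bounded. Hence $\zeta_\star$ is carried by
\[
 S_0:=\Big\{x:\limsup_{r\to0}r^{1-n}\zeta_\star(B_r(x))>0\Big\}.
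\]
This Borel set has $\sigma$-finite $\cH^{n-1}$-measure \cite[Theorem~6.9]{Ma}.

\subsection{Rectifiability and absolute continuity}

The measure $T_\star-\zeta_\star I$ takes values in $\cK$, so $\zeta_\star\ll|T_\star|$. At $\zeta_\star$-almost every point, the polar of $T_\star$ lies in $tI+\cK$ for some $t>0$. It therefore has rank at least $n-1$. By Theorem~\ref{thm:ADHR}, $\zeta_\star$ vanishes on every $\mathcal I^{n-1}$-null Borel set. In particular, $\zeta_\star\ll\cH^{n-1}$.

Decompose $S_0$ into a countably rectifiable set and countably many purely unrectifiable sets of finite $\cH^{n-1}$-measure. The latter are $\mathcal I^{n-1}$-null by the Besicovitch--Federer theorem \cite[Theorem~18.1]{Ma}. Therefore $\zeta_\star=\Theta\,\cH^{n-1}\llcorner\Sst$ with $\Sst$ countably rectifiable and $\Theta>0$.

Remove from $\Sst$ a $\zeta_\star$-null set that carries the part of $\nu_\star$ singular to $\zeta_\star$. Since $|\mu_\star|\le2\nu_\star$, the representations in assertion (1) follow.

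\subsection{Discrepancy and stress balance}

For $\cH^{n-1}$-almost every $x\in\Sst$, the $(n-1)$-dimensional blow-ups of $\zeta_\star$ at $x$ converge to $\Theta(x)\cH^{n-1}\llcorner T_x\Sst$. Differentiation with respect to $\zeta_\star$ shows that those of $\nu_\star$ and $T_\star$ converge to $e(x)$ and $A(x)$ times $\cH^{n-1}\llcorner T_x\Sst$. It also shows that
\[
 (|\diver T_\star|+\omega_\star)(B_r(x))=O(r^{n-1}).
\]
Dividing \eqref{eq:limit} by $r^{n-1}$ and letting $r\to0$ gives $\Theta\log(2+1/\Theta)\le Ce$. This completes assertion (1).

The blow-up of $T_\star$ is divergence-free, which forces $A\nn=0$. That is, $m\nn=e\nn$. Since $\tr m=2e-2\Theta$, we get $\tr(PmP)=e-2\Theta$. As $m\ge0$, this implies $0\le PmP\le(e-2\Theta)P$. These relations prove \eqref{eq:disc}.

Off $\Sst$ the measure $\zeta_\star$ vanishes, so $T_\star=A\,\cH^{n-1}\llcorner\Sst+T^b$. If $g_j=0$, passing to the limit in \eqref{eq:inner} gives \eqref{eq:balance}.

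Let $n=2$. Then $PmP=(e-2\Theta)P$, so $A=2\Theta P$. The measure $T^b$ is symmetric and trace-free, so its polar is invertible. Theorem~\ref{thm:ADHR} with $\ell=2$ shows that it has no singular part. If $g_j=0$, then $\diver T^b=0$ in $\Omega\setminus\supp\zeta_\star$, and this is the Cauchy--Riemann system for $\Phi$. Assertions (3)--(5) are proved.

\subsection{The phases}

Let $w_{j,\alpha}:=\chi(\dist(u_j,\cN_\alpha))$. Its gradient vanishes unless $d(u_j)\ge\delta_0$. By \eqref{eq:forced},
\[
 |\nabla w_{j,\alpha}|\le C\eps_j^{-1}\mathbf 1_{\{d(u_j)\ge\delta_0\}}\le C\eps_j^{-1}V(u_j).
\]
Thus $w_{j,\alpha}$ converges in $L^1$ along a subsequence. Since $d(u_j)\to0$ in $L^2$, the limits are the indicator functions of a partition $(E_\alpha)$, and $\dist(u_j,\cN_\alpha)\to0$ in $L^1(E_\alpha)$. Lower semicontinuity gives
\[
 \cH^{n-1}\llcorner(\Omega\cap\partial^*E_\alpha)=|D\mathbf 1_{E_\alpha}|\le C\zeta_\star .
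\]
This proves assertion (2) and completes the proof of Theorem~\ref{thm:main}.\qed

\subsection{Gradient flows and isolated wells}

\begin{proof}[Proof of Corollary~\ref{cor:flow}]
By the maximum principle and parabolic estimates at scale $\eps_j$, the map $u_j(\cdot,t)$ satisfies \eqref{eq:forced} for $t\ge\eps_j^2$, with $g_j=-\eps_j\partial_tu_j$. The energy identity gives
\[
 \cE_{\eps_j}(u_j(\cdot,t);\Omega)\le E_0,\qquad \int_0^\infty\!\!\int_\Omega\eps_j^{-1}|g_j|^2\le E_0 .
\]
By Fatou's lemma, for almost every $t$ the quantity $\eps_j^{-1}\int|g_j|^2$ is bounded along a subsequence. The argument above applies to that subsequence. For tangent $X$, identity \eqref{eq:inner} and the Cauchy--Schwarz inequality give $|\int DX:\mathrm dT_\star|\le C_t\|X\|_{L^2(\nu_\star)}$. The Riesz representation theorem provides $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
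The last assertion of Lemma~\ref{lem:near} gives $\nu_\star\le C\zeta_\star$, and hence $T^b=0$. Put $a_x(r):=r^{1-n}\zeta_\star(B_r(x))$. By \eqref{eq:limit}, there is $\eta>0$ such that $a_x(3r)\le\eta$ implies $a_x(r)\le\frac12a_x(3r)$. By iteration, if $a_x(r)\le\eta$ for one $r\le1$, then $x\notin S_0$.

If $\zeta_\star(B_{2r}(x_0))\le\eta r^{n-1}$, this applies to every $x\in B_r(x_0)\cap\supp\zeta_\star$. By Section~\ref{sec:dens}, $\zeta_\star(B_r(x_0))=0$. This proves the lower bound at all points of $\supp\zeta_\star=\supp\nu_\star$. It follows that $\cH^{n-1}\llcorner\supp\nu_\star\le C\zeta_\star$, so $\supp\nu_\star$ and $\Sst$ differ by an $\cH^{n-1}$-null set.
\end{proof}

\subsection{A curved interface}\label{sec:circle}

Let $\Omega=\{1<|z|<3\}\subset\mathbb C$ and $V(y)=\frac12|y|^2(1-|y|^2)^2$ on $\mathbb C$. The wells are the origin and the unit circle. Choose integers $N_\eps$ with $\eps N_\eps^2\to1$. For $u=v(r)e^{\mathrm iN_\eps\vartheta}$ with $v$ real,
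\[
 \frac{\cE_\eps(u;\Omega)}{2\pi}=\int_1^3\Big[\frac\eps2v'^2+\frac{v^2(1-v^2)^2}{2\eps}+\frac{\eps N_\eps^2v^2}{2r^2}\Big]r\dd r .
\]
Critical points of this functional give solutions of \eqref{eq:AC}. It is a weighted Modica--Mortola functional with a continuous perturbation. Its $\Gamma$-limit in $L^2$ is
\[
 \frac14\int_1^3r\dd|Dv|+\frac12\int_1^3\frac{v^2}r\dd r,\qquad v\in BV((1,3);\{0,\pm1\}).
\]
At $v=\mathbf 1_{(R,3)}$ the limit equals $\frac R4+\frac12\log\frac3R$, which has a strict minimum at $R=2$. Any additional jump costs at least $1/4$. So $\mathbf 1_{(2,3)}$ is an isolated local minimizer.

The argument of Kohn and Sternberg \cite{KS} yields local minimizers $v_\eps\to\mathbf 1_{(2,3)}$ whose energies converge. Convergence of the energy forces equipartition between the first two terms. Therefore
\[
 \zeta_\star=\tfrac18\,\cH^1\llcorner\partial B_2,\qquad \Phi(z)=\frac1{2z^2}\,\mathbf 1_{\{|z|>2\}} .
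\]
The circle is not a stationary varifold. Its tension $2\Theta=1/4$ times its curvature $1/2$ equals the jump $1/8$ of the normal bulk stress, as \eqref{eq:balance} requires.

\end{document}
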